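# Pure Differential Privacy Costs Only a Factor of log|X|

Claude

*Autonomous unpublished manuscript*

## Abstract

How many more samples can pure differential privacy require than approximate differential privacy? We answer this for statistical tasks, up to a constant factor.

Suppose a task on a data domain $X$ is solvable with $n$ samples under $(1,c/n)$-differential privacy, for a small constant $c$. Then it is solvable under pure $\varepsilon$-differential privacy with $O(n\log|X|/\varepsilon)$ samples. For $e^{-n}\le\delta_0\le n^{-2}$ and $\delta\le\delta_0$, improving $(1,\delta_0)$-privacy to $(\varepsilon,\delta)$-privacy takes
$$O\!\left(\frac n\varepsilon\,\min\left\{\log|X|,\ \frac{\log(1/\delta)}{\log(1/\delta_0)}\right\}\right)$$
samples. We prove a matching lower bound. The best previous general conversion needed about $n^2$ samples even to reduce $\delta$.

The proof extends an idea of Chen and Peng from the Gaussian mechanism to arbitrary algorithms. The conversion is information-theoretic.

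## 1. Introduction

An algorithm $M:X^n\to Y$ is **$(\varepsilon,\delta)$-DP** if
$$\Pr[M(z)\in S]\le e^\varepsilon\Pr[M(z')\in S]+\delta$$
for all events $S$ and all inputs $z,z'$ that differ in one record. The case $\delta=0$ is *pure* privacy.

A **statistical task** is a family of distributions on $X$, each with a set of acceptable outputs. An algorithm solves it with failure probability $\phi$ if, given i.i.d. samples from any distribution in the family, its output is acceptable with probability at least $1-\phi$. This covers learning, estimation, testing and stochastic optimization.

Pure and approximate privacy have been separated and compared one problem at a time [HT10, De12, BNS13, SU16]. We ask the general question:

> Given an approximately private algorithm for a task, how many samples are needed to make $\delta$ much smaller, or zero?

### 1.1 Previous results

**Reducing $\delta$.** Subsampling $n$ of $m$ records multiplies $\delta$ by only $n/m$ [BBG18]. Bun, Livni and Moran [BLM20] asked for an explicit way to boost $\delta$.

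The best general answer I know is due to Bun et al. [BGH+23]. For finite $Y$ and a sufficiently small inverse-polynomial $\delta_0$, they reach $(\varepsilon,\delta)$-DP with $\tilde O(n^2\log(1/\delta)/\varepsilon)$ samples. Their proof passes through replicability, and they show that this step must lose quadratically. That left open whether the loss is needed for privacy itself.

**Reaching $\delta=0$.** Mixing the output with a uniform one gives pure privacy once $\delta$ is below roughly $1/|Y|$. This is folklore, and was developed further by Lin, Wang, Ma and Wang [LWMW25]. Together with [BGH+23] it gives $\tilde O(n^2\log|Y|/\varepsilon)$ samples, where $\log|Y|$ can itself be of order $n\log|X|$.

**Special cases.**

- Bun, Nelson and Stemmer [BNS18] purify noninteractive local protocols.
- Bun and Steinke [BS16] purify concentrated-DP answers to linear queries, with a quadratic loss.
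- Fitzsimons [Fit26] and Zou [Zou26] purify private multiplicative weights and obtain the optimal worst-case rate for query release.
- Chen and Peng [CP26] purify Gaussian releases of linear queries.

The last three papers use the explicit form of the mechanism's likelihood.

### 1.2 New results

Throughout, $X$ is finite or countable, $|X|\ge2$, and $\ln(1/0)=\infty$. Given $M:X^n\to Y$ and $x\in X^m$, let $P_x$ be the output law of $M$ on $n$ records drawn from $x$ without replacement.

**Theorem 1 (conversion).** *Let $e^{-n}\le\beta\le1/e$, and let $M:X^n\to Y$ be $(1,\beta^2/n)$-DP. Let $0<\varepsilon\le1$, $0\le\delta<1$, and*
$$m\ \ge\ \frac{200\,n}{\varepsilon}\,\min\left\{\ln|X|,\ 1+\frac{\ln(1/\delta)}{\ln(1/\beta)}\right\}.$$
*Then there is an $(\varepsilon,\delta)$-DP algorithm $M'$ on $X^m$ such that*
$$d_{\rm TV}(M'(x),P_x)\le6\beta\qquad\text{for every }x\in X^m.$$

A subsample of an i.i.d. sample is i.i.d. So $M'$ solves every statistical task that $M$ solves, with failure probability larger by at most $6\beta$. Nothing depends on the size of $Y$.

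**Theorem 2 (lower bound).** *Let $d\ge1$ be an integer, let $n\ge80d$, and let $(100d)^2\le|X|<\infty$. There is a statistical task on $X$ with the following properties.*

1. *For every $\varepsilon_0\in[1/d,1]$, some $(\varepsilon_0,e^{-\varepsilon_0d})$-DP algorithm solves it with $n$ samples and failure probability $0.01$.*
2. *For $0<\varepsilon\le1$ and $0\le\delta\le(\varepsilon/8)^2$, every $(\varepsilon,\delta)$-DP algorithm that solves it with $m$ samples and failure probability $1/2$ has*
$$m\ \ge\ \frac{n}{2000\,\varepsilon}\min\left\{\ln|X|,\ \frac{\ln(1/\delta)}d\right\}.$$

To combine the theorems, consider all tasks on a finite $X$ that are solvable under $(1,\delta_0)$-DP with $n$ samples and failure probability $0.1$. Let $m^*$ be the least number of samples that suffices for all of them under $(\varepsilon,\delta)$-DP with failure probability $0.2$.

**Corollary 3.** *Suppose $n\ge3600$, $e^{-n/160}\le\delta_0\le n^{-2}$ and $|X|\ge(200\ln(1/\delta_0))^2$. For $0<\varepsilon\le 1$ and $0\le\delta\le\min\{\delta_0,(\varepsilon/8)^2\}$,*
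$$m^*=\Theta\!\left(\frac n\varepsilon\min\left\{\ln|X|,\ \frac{\ln(1/\delta)}{\ln(1/\delta_0)}\right\}\right),$$
*with absolute constants. In particular, $m^*=\Theta(n\ln|X|/\varepsilon)$ for pure privacy.*

*Proof.* For the upper bound, apply Theorem 1 with $\beta=\sqrt{n\delta_0}\le1/60$. Since $n\le\delta_0^{-1/2}$, we have $\ln(1/\beta)\ge\frac14\ln(1/\delta_0)$. For the lower bound, apply Theorem 2 with $\varepsilon_0=1$ and $d=\lceil\ln(1/\delta_0)\rceil\le2\ln(1/\delta_0)$. ∎

### 1.3 The idea and its sources

In their work on private subgraph counting, Chen and Peng [CP26] replace a Gaussian release by a pure one in three steps:

1. Cap the slope of the log-density along the directions in which neighbouring inputs can move it.
2. Show that the cap is inactive on typical outputs.
3. Show that the normalizing constant barely changes.

The new release is close to the old one in total variation, so it inherits its accuracy guarantees. Their proof relies on the convex Gaussian potential and on Gaussian isoperimetry.

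We follow the same plan for an arbitrary algorithm, where neither tool is available. Subsampling supplies the missing structure. The directions to cap become deletions of records. Deleting a set $A$ multiplies the weight of an output $y$ by the posterior probability that the subsample avoided $A$. Section 3 imposes the cap. Section 4 shows that these posterior probabilities are large, for all $A$ at once.

Lipschitz envelopes of output densities also appear in [BCSZ18, Fit26], and constructions that use only deletions appear in [CD20, LRSS25]. Section 4 uses the Stein–Chen method [Che75]. Its starting inequality is in the spirit of one-run privacy auditing [SNJ23, MMC24].

## 2. Notation

We let $M$ permute its input uniformly at random before running. This preserves its privacy and does not change $P_x$. Its output law then depends only on the multiset $z$ of records, and we write $p_z(y)=\Pr[M(z)=y]$.

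We write the proofs for countable $Y$. For a general measurable $Y$, take $p_z$ to be densities with respect to a measure that dominates the countably many laws $M(z)$, and read sums over $y$ as integrals.

For $x\in X^m$ and $A\subseteq[m]$, let $x_A$ be the multiset of records indexed by $A$, and put $x-A=x_{[m]\setminus A}$. A sum over $J\subseteq v$, where $v$ is a multiset, ranges over subsets of its positions.

Once $x$ is fixed, probabilities refer to the following experiment. Draw a uniform $n$-subset $I\subseteq[m]$, and then draw $y\sim p_{x_I}$. Thus $y\sim P_x$. We condition only on outputs with $P_x(y)>0$.

## 3. Capping the slopes

Fix $0<\varepsilon\le1$, $0\le\delta<1$ and $0<\beta<1$. Put
$$\eta=\frac{\beta\delta}6,\qquad k=\left\lceil\frac4\varepsilon\ln\frac1\eta\right\rceil,$$
with $k=\infty$ when $\delta=0$.

Suppose that we have a function $U_v:Y\to[0,\infty)$ for every multiset $v$ of at most $m$ records. Call this family **admissible** if

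- $U_{v-a}(y)\le U_v(y)$ for all $a\in v$ and all $y$, and
- $\sum_yU_x(y)\le1+\beta$ whenever $|x|=m$.

Define capped weights recursively by $Q_\varnothing=U_\varnothing$ and
$$Q_v(y)=\min\Big\{U_v(y),\ \min_{a\in v}\big[e^{\varepsilon/2}Q_{v-a}(y)+\eta\,U_v(y)\big]\Big\}.\tag{1}$$

Add a failure symbol $\bot$ with weight $Q_x(\bot)=\beta$. Let $Z_x=\beta+\sum_{y\in Y}Q_x(y)$, so that $\beta\le Z_x\le1+2\beta$. **The algorithm $M'(x)$ samples from $Q_x/Z_x$.**

**Lemma 4.** *For every admissible family, the following hold.*

*(i) $M'$ is $(\varepsilon,\delta)$-DP.*

*(ii) Fix $x\in X^m$. Suppose that $r:Y\to[0,1]$ satisfies*
$$U_{x-A}(y)\ \ge\ e^{-\varepsilon|A|/4}\,r(y)P_x(y)\tag{2}$$
*for all $y$ and all $A\subseteq[m]$ with $|A|\le k$. Then*
$$d_{\rm TV}(M'(x),P_x)\le2\beta+\mathbb E[1-r(y)].$$

*Proof of (i).* We first show that $Q_{v-a}\le Q_v$ pointwise, by induction on $|v|$. It suffices to check that each term in the minimum (1) is at least $Q_{v-a}$.

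- The first term satisfies $U_v\ge U_{v-a}\ge Q_{v-a}$.
- The term indexed by $a$ is at least $e^{\varepsilon/2}Q_{v-a}$.
- For the term indexed by $a'\ne a$, the definition of $Q_{v-a}$ and the induction hypothesis give
$$Q_{v-a}\le e^{\varepsilon/2}Q_{v-a-a'}+\eta U_{v-a}\le e^{\varepsilon/2}Q_{v-a'}+\eta U_v.$$

Now let $x=v+a$ and $x'=v+a'$ be neighbours. On $Y$,
$$Q_x\le e^{\varepsilon/2}Q_v+\eta U_x\le e^{\varepsilon/2}Q_{x'}+\eta U_x.$$
Hence, for every $S\subseteq Y\cup\{\bot\}$,
$$Q_x(S)\le e^{\varepsilon/2}Q_{x'}(S)+2\eta.$$

Note that $2\eta\le\delta Z_x/3$. Exchanging $x$ and $x'$ and taking $S=Y\cup\{\bot\}$ gives $Z_{x'}\le(e^{\varepsilon/2}+\delta/3)Z_x$. Therefore
$$\frac{Q_x(S)}{Z_x}\le e^{\varepsilon/2}\Big(e^{\varepsilon/2}+\frac\delta3\Big)\frac{Q_{x'}(S)}{Z_{x'}}+\frac\delta3\le e^\varepsilon\,\frac{Q_{x'}(S)}{Z_{x'}}+\delta,$$
where the last step uses $e^{\varepsilon/2}\le2$.

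*Proof of (ii).* We show by downward induction on $|A|\le\min\{k,m\}$ that
$$Q_{x-A}(y)\ge e^{-\varepsilon|A|/2}\,r(y)P_x(y).\tag{3}$$

- If $|A|=m$, then $Q_{x-A}=U_{x-A}$, and (2) gives (3).
- If $|A|=k$, every term in (1) is at least $\eta U_{x-A}$. Since $\eta\ge e^{-\varepsilon k/4}$, (2) again gives (3).
- Otherwise, the first term in (1) satisfies the bound by (2). Every other term satisfies it by the induction hypothesis.

Taking $A=\varnothing$ gives $\Pr[M'(x)=y]\ge r(y)P_x(y)/(1+2\beta)$. The laws $M'(x)$ and $P_x$ therefore overlap in mass at least $\mathbb E[r]/(1+2\beta)\ge\mathbb E[r]-2\beta$. ∎

## 4. The posterior of the subsample

In this section $M$ is $(1,\beta^2/n)$-DP, $m\ge11n$, and $x\in X^m$ is fixed. Put
$$\kappa=\frac{3n}m,\qquad \ell=\ln\frac1\beta\in[1,n].$$
Since $m\ge11n$, we have $en/(m-n+1)\le\kappa$.

We must control $|I\cap A|$ for exponentially many sets $A$. To avoid a union bound, we let $A$ depend on the output.

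**Lemma 5.** *Let $y\mapsto A(y)\subseteq[m]$ be any map. Put $B=|I\cap A(y)|$ and $\mu=\kappa|A(y)|$. For every $g:Y\times\mathbb Z_{\ge0}\to[0,G]$,*
$$\mathbb E[B\,g(y,B)]\le\mathbb E\Big[\mu\Big(\big(1-\tfrac Bn\big)g(y,B+1)+\tfrac Bn\,g(y,B)\Big)\Big]+G\beta^2.$$

*Proof.* Draw a uniform $(n-1)$-subset $J\subseteq[m]$. Then draw $i$ and $j$ independently and uniformly from $[m]\setminus J$. Define
$$F(y)=\mathbf 1[i\in A(y)]\cdot g\big(y,\,1+|J\cap A(y)|\big)\in[0,G].$$
We compare two experiments. In both, $I$ is a uniform $n$-subset and $y\sim p_{x_I}$.

*In the first, $I=J\cup\{i\}$.* Given $(I,y)$, the index $i$ is uniform in $I$. So
$$\mathbb E_1[F]=\tfrac1n\,\mathbb E[B\,g(y,B)].$$

*In the second, $I=J\cup\{j\}$.* Given $(J,j,y)$, the index $i$ lies in $A(y)$ with probability at most $|A(y)|/(m-n+1)$. Given $(I,y)$, the index $j$ is uniform in $I$. Thus $1+|J\cap A(y)|$ equals $B$ with probability $B/n$, and equals $B+1$ otherwise. So
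$$\mathbb E_2[F]\le\mathbb E\Big[\frac{|A(y)|}{m-n+1}\Big(\big(1-\tfrac Bn\big)g(y,B+1)+\tfrac Bn\,g(y,B)\Big)\Big].$$

For fixed $(J,i,j)$, the two inputs to $M$ differ in at most one record. Integrating the privacy inequality over the level sets of $F$ gives
$$\mathbb E_1[F]\le e\,\mathbb E_2[F]+G\beta^2/n.$$
Multiplying by $n$ proves the lemma. ∎

**Lemma 6.** *There is a function $r:Y\to[0,1]$ with $\mathbb E[1-r(y)]\le4\beta$ such that the following hold for every $y$ with $P_x(y)>0$ and every $A\subseteq[m]$. Write $\mu=\kappa|A|$.*

*(a) If $\mu\le\ell/2$, then $\Pr[I\cap A=\varnothing\mid y]\ge e^{-2\mu}\,r(y)$.*

*(b) $\Pr\big[\,|I\cap A|\le4\mu\mid y\,\big]\ge r(y)/2$.*

*Proof.* **Step 1.** Define
$$r_1(y)=\min_{A:\ \kappa|A|\le\ell/2}\ e^{2\kappa|A|}\,\Pr[I\cap A=\varnothing\mid y].$$
The choice $A=\varnothing$ shows that $r_1(y)\le1$. Let $A(y)$ be the first minimizer in a fixed order, and define $B$ and $\mu$ as in Lemma 5. Set $g(y,0)=0$ and
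$$g(y,b)=\int_0^1t^{b-1}e^{2\mu(1-t)}\,dt\qquad(b\ge1).$$
Then $0\le g\le e^\ell=1/\beta$. For every $b\ge0$,
$$b\,g(y,b)-2\mu\,g(y,b+1)=\int_0^1\frac{d}{dt}\Big(t^be^{2\mu(1-t)}\Big)dt=1-e^{2\mu}\,\mathbf 1[b=0].\tag{4}$$

Since $\mu/n\le1/2$, Lemma 5 with $G=1/\beta$ gives
$$\mathbb E[B\,g(y,B)]\le\mathbb E[\mu\,g(y,B+1)]+\tfrac12\mathbb E[B\,g(y,B)]+\beta.$$
Rearranging, $\mathbb E[B\,g(y,B)-2\mu\,g(y,B+1)]\le2\beta$. By (4), this says that
$$\mathbb E[1-r_1(y)]\le2\beta.$$

**Step 2.** Call $y$ *bad* if some $A$ satisfies $\Pr\big[\,|I\cap A|>4\kappa|A|\ \big|\ y\,\big]>1/2$. Now let $A(y)$ be the first such set when $y$ is bad, and $A(y)=\varnothing$ otherwise. Redefine $B$ and $\mu$ accordingly.

Set $g(y,b)=1/b$ if $y$ is bad and $b>4\mu$, and set $g(y,b)=0$ otherwise. Then $g\le1$, and $\mu\,g(y,b)\le\frac14\mathbf 1[y\text{ bad}]$ for all $b$. Lemma 5 gives
$$\tfrac12\Pr[y\text{ bad}]\le\Pr[y\text{ bad},\ B>4\mu]=\mathbb E[B\,g(y,B)]\le\tfrac14\Pr[y\text{ bad}]+\beta^2.$$
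Hence $\Pr[y\text{ bad}]\le4\beta^2\le2\beta$.

Finally, put $r(y)=0$ if $y$ is bad or $P_x(y)=0$, and $r(y)=r_1(y)$ otherwise. Then (a) and (b) hold, and $\mathbb E[1-r]\le4\beta$. ∎

## 5. Proof of Theorem 1

The hypothesis gives $m\ge200n\ln2\ge11n$, so Lemma 6 applies to every $x$. We construct an admissible family $U$ for which (2) holds at every $x$, with $r$ taken from Lemma 6. Lemma 4 then gives privacy and total variation distance at most $2\beta+4\beta=6\beta$.

Inequality (2) is trivial when $P_x(y)=0$, so assume $P_x(y)>0$. There is one case for each term of the minimum.

### Case 1: reducing δ

Suppose $\delta>0$ and $m\ge200n\Lambda/\varepsilon$, where $\Lambda=1+\ln(1/\delta)/\ell$. Then $\kappa\le0.015\,\varepsilon/\Lambda$. Take $U=U^0$, where
$$U^0_v(y)=\binom mn^{-1}\sum_{J\subseteq v,\ |J|=n}p_J(y).$$
This family is monotone in $v$, and $U^0_x=P_x$, so it is admissible. By Bayes' rule,
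$$U^0_{x-A}(y)=P_x(y)\,\Pr[I\cap A=\varnothing\mid y].\tag{5}$$

We have $\ln(1/\eta)=\ln6+\ell\Lambda\le3\ell\Lambda$, so $k\le13\ell\Lambda/\varepsilon$. Every $A$ with $|A|\le k$ therefore satisfies
$$\mu=\kappa|A|\le0.195\,\ell\le\ell/2.$$
Also $2\mu\le\varepsilon|A|/4$. So (5) and Lemma 6(a) give (2).

### Case 2: pure privacy

Suppose $N=|X|<\infty$ and $m\ge200n\ln N/\varepsilon$. We apply Lemma 4 with $\delta=0$, so (2) is needed for all $A\subseteq[m]$. With $\mu=\kappa|A|$, the bound on $m$ gives
$$16\,\mu\ln N\le\varepsilon|A|/4.\tag{6}$$

The family $U^0$ no longer suffices, because it vanishes once most records are deleted. We add a small amount of weight for subsamples in which $b$ of the records are arbitrary. For $0\le b\le n$, put
$$U^b_v(y)=\binom m{n-b}^{-1}\sum_{J\subseteq v,\ |J|=n-b}\ \ \sum_{u\in X^b}p_{J+u}(y),$$
and define
$$U_v=U^0_v+\beta\sum_{b=1}^n(2N)^{-b}\,U^b_v.$$
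Each $U^b_v$ is monotone in $v$, and $\sum_yU^b_x(y)=N^b$ when $|x|=m$. Hence $\sum_yU_x(y)\le1+\beta$, and $U$ is admissible.

**Small sets: $\mu\le\ell/2$.** By (5) and Lemma 6(a), $U_{x-A}(y)\ge e^{-2\mu}r(y)P_x(y)$. Together with (6), this gives (2).

**Large sets: $\mu>\ell/2$.** Splitting $I$ into its parts inside and outside $A$ gives
$$P_x(y)\Pr\big[\,|I\cap A|=b\mid y\,\big]=\binom mn^{-1}\sum_{\substack{T\subseteq A\\|T|=b}}\ \sum_{\substack{J\subseteq[m]\setminus A\\|J|=n-b}}p_{x_J+x_T}(y).$$
For each $T$, the records $x_T$ form one of the tuples $u$ in the definition of $U^b_{x-A}$. Moreover,
$$\binom m{n-b}\Big/\binom mn\le\Big(\frac n{m-n+1}\Big)^b\le\kappa^b.$$
Therefore
$$P_x(y)\Pr\big[\,|I\cap A|=b\mid y\,\big]\le\binom{|A|}b\kappa^b\,U^b_{x-A}(y)\le e^\mu\,U^b_{x-A}(y),$$
where the last step uses $\mu^b/b!\le e^\mu$.

For $0\le b\le\min\{4\mu,n\}$, the coefficient of $U^b$ in $U$ is at least $\beta(2N)^{-4\mu}$. Summing over these $b$ and applying Lemma 6(b),
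$$U_{x-A}(y)\ge\frac\beta2\,(2N)^{-4\mu}\,e^{-\mu}\,r(y)P_x(y).$$

Since $\ell\ge1$ and $\mu>\ell/2$, we have $\beta/2\ge e^{-2\ell}\ge e^{-4\mu}$. Since $N\ge2$, we have $5+4\ln(2N)\le16\ln N$. Thus
$$U_{x-A}(y)\ge e^{-16\mu\ln N}\,r(y)P_x(y),$$
and (6) gives (2). This completes the proof of Theorem 1. ∎

## 6. Proof of Theorem 2

Let $N=|X|$, and let $q$ be the largest power of two with $q^2<N$. Then $N\le4q^2$. It follows that $q\ge50d$, $q\ge64$ and $\ln q\ge\frac13\ln N$. Identify a subset of $X$ with $\mathbb F_q^2\cup\{\star\}$, and put $\alpha=80d/n\le1$.

For a polynomial $f$ over $\mathbb F_q$ of degree less than $d$, define a distribution $\mathcal D_f$ as follows. With probability $\alpha$ it gives a uniform point $(t,f(t))$ on the graph of $f$. Otherwise it gives $\star$. The task is to output $f$ from samples of $\mathcal D_f$.

**Part 1.** We use the standard stability-based release [DL09, BNS13]. The *score* of a polynomial of degree less than $d$ is the number of distinct input points on its graph. Let $\hat f$ have the highest score, with ties broken in a fixed order. Let $\Gamma$ be the gap between the two highest scores. Output $\hat f$ if
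$$\Gamma+\mathrm{Lap}(2/\varepsilon_0)>2d+2,$$
and output $\bot$ otherwise.

*Privacy.* Changing one record changes each score by at most $1$, and so changes $\Gamma$ by at most $2$. If two neighbours have the same $\hat f$, their output probabilities are within a factor $e^{\varepsilon_0}$. If not, both have $\Gamma\le2$, and each outputs $\bot$ except with probability at most $\frac12e^{-\varepsilon_0d}$. So the algorithm is $(\varepsilon_0,e^{-\varepsilon_0d})$-DP.

*Accuracy.* Until $20d\le q/2$ distinct points of the graph have appeared, each sample is a new such point with probability at least $\alpha/2$. By a Chernoff bound, the probability that fewer than $20d$ appear is at most
$$\Pr[\mathrm{Bin}(n,\alpha/2)<20d]\le e^{-5d}.$$
Every polynomial other than $f$ has score at most $d-1$. So if $20d$ points appear, then $\hat f=f$ and $\Gamma\ge19d+1$. The test then fails with probability at most $\frac12e^{-8\varepsilon_0d}$. The total failure probability is at most $e^{-5}+\frac12e^{-8}<0.01$.

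**Part 2.** This is a packing argument [HT10]. Let $M'$ be an $(\varepsilon,\delta)$-DP algorithm that solves the task with $m$ samples and failure probability $1/2$. There are $q^d$ polynomials, so some $f$ satisfies $\Pr[M'(\star^m)=f]\le q^{-d}$.

By Markov's inequality, a sample from $\mathcal D_f^m$ has at most $4\alpha m$ records other than $\star$ with probability at least $3/4$. So on some such dataset, $M'$ outputs $f$ with probability at least $1/4$. Group privacy gives
$$\tfrac14\le e^{4\alpha m\varepsilon}\big(q^{-d}+\delta/\varepsilon\big).$$
Using $q\ge64$ and $\delta\le(\varepsilon/8)^2$,
$$4\alpha m\varepsilon\ge\min\Big\{\ln\frac{q^d}8,\ \ln\frac\varepsilon{8\delta}\Big\}\ge\frac12\min\Big\{d\ln q,\ \ln\frac1\delta\Big\}.$$
Substituting $\alpha=80d/n$ and $\ln q\ge\frac13\ln N$ proves the bound. ∎

Taking $\varepsilon_0=\varepsilon$ and $d\ge1/\varepsilon$ shows that pure privacy can need $\Omega(n\ln|X|/\varepsilon)$ samples even when the original algorithm already has the target $\varepsilon$.

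**The hypothesis $\delta_0\le c/n$ cannot be relaxed to $\delta_0=1/n$.** Let $X=[K]\times[10]$. Given uniform samples from the graph of an unknown $f:[K]\to[10]$, the task is to output a point of that graph. Outputting a random record always succeeds and is $(0,1/n)$-DP.

Now take a $(1,0)$-DP algorithm with $m\le\sqrt K/4$ samples, and let $f$ be uniformly random. The first coordinates of the samples are distinct with probability at least $31/32$. Condition on such first coordinates. For each $a\in[K]$, resampling $f(a)$ changes at most one record, so
$$\Pr[\text{output}=(a,f(a))]\le\tfrac e{10}\,\Pr[\text{output has first coordinate }a].$$
Summing over $a$, the success probability is at most $e/10+1/32<1/2$. So pure privacy needs $\Omega(\sqrt{|X|})$ samples for this task.

## 7. Two consequences

### 7.1 Interior points

Theorem 1 holds for every dataset, so it also preserves worst-case guarantees that survive subsampling. An example is the *interior point problem* on a finite ordered domain: output a value between the smallest and largest record.

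Let $L=\max\{2,\log^*|X|\}$. Cohen, Lyu, Nelson, Sarlós and Stemmer [CLN+23] solve this problem under $(\varepsilon,\delta)$-DP, with any fixed failure probability, using $O(L\log^2(L/\delta)/\varepsilon)$ records. Theorem 1 makes the dependence on $\log(1/\delta)$ linear.

**Corollary 7.** *For $0<\varepsilon\le1$ and $0<\delta<1$, the interior point problem can be solved under $(\varepsilon,\delta)$-DP with failure probability $0.1$ using $O(L\log L\cdot\log(L/\delta)/\varepsilon)$ records.*

*Proof.* Take $n=\lceil CL\ln^2L\rceil$ for a large constant $C$. The cited result gives a $(1,n^{-3})$-DP algorithm on $n$ records with failure probability $0.05$. Apply Theorem 1 with $\beta=1/n$. The number of records needed is
$$O\!\left(\frac{L\log^2L}\varepsilon\Big(1+\frac{\log(1/\delta)}{\log L}\Big)\right).$$
An interior point of a subsample is an interior point of the whole dataset. So the failure probability is at most $0.05+6/n\le0.1$. ∎

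### 7.2 Privacy lower bounds imply membership attacks

Lemma 4 does not assume that $M$ is private. For an arbitrary $M$, define
$$\mathrm{tr}(x)=\mathbb E\Big[\max_{i\in[m]}\Pr[i\in I\mid y]\Big].$$
This is the best success probability of an attacker who knows $x$ and $M$, sees $y$, and must name one member of the subsample. A blind guess succeeds with probability $n/m$.

**Proposition 8.** *Let $M:X^n\to Y$ be any algorithm. Let $m\ge n$ and $\delta>0$, and let $\varepsilon,\beta,k$ be as in Section 3. There is an $(\varepsilon,\delta)$-DP algorithm $M'$ with*
$$d_{\rm TV}(M'(x),P_x)\le2\beta+k\cdot\mathrm{tr}(x)\qquad\text{for all }x\in X^m.$$

*Proof.* Apply Lemma 4 with $U=U^0$ and $r(y)=\max\{0,\ 1-k\max_i\Pr[i\in I\mid y]\}$. Equation (5) and a union bound over $i\in A$ give (2). ∎

Suppose that no $(\varepsilon,\delta)$-DP algorithm solves a task with $m$ samples and failure probability $0.4$. Take any algorithm that solves it with $n\le m$ samples and failure probability $0.1$, and apply Proposition 8 with $\beta=0.1$. Then, on some distribution of the task, an attacker names a member of its sample with probability at least $0.1/k=\Omega(\varepsilon/\log(2/\delta))$. This holds however small $n/m$ is.

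## 8. Scope

The algorithm $M'$ uses the output probabilities of $M$ and is not efficient in general. It reproduces $M$ on a subsample, so it does not preserve guarantees that subsampling destroys. It does not cover mechanisms that interact with an analyst.

The bounds are optimal over all tasks, but particular tasks can do better. For worst-case query release, the specialized results of [Fit26, Zou26] are sharper by logarithmic factors.
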